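\documentclass[preprint,10pt]{elsarticle}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ub}{\bar u}
\newcommand{\lb}{\bar\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}

\begin{document}
\begin{frontmatter}
\title{On the boundedness and convergence of entropy stable discontinuous Galerkin methods without limiters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Entropy stable discontinuous Galerkin (DG) methods satisfy an entropy inequality for as long as the discrete solution stays in the physical state space. It is not known in general whether it stays there, or whether it converges once shocks form. In this work, we answer both questions for a class of one-dimensional systems which contains isentropic gas dynamics, the shallow water equations and the $p$-system. We consider the semi-discrete scheme of Chan with Lax--Friedrichs penalization, of any degree $N\ge1$, with no limiter, filter or artificial viscosity. For all bounded data sufficiently close to a non-sonic constant state, the scheme has a global solution, which obeys a maximum norm bound uniform in time and in the mesh size. Subsequences converge strongly to entropy solutions. No a priori bound is assumed, and the data need not have bounded variation.
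\end{abstract}
\end{frontmatter}

\section{Introduction}

High order DG methods can be made to satisfy a discrete entropy inequality, both for scalar equations \cite{JS} and, through summation by parts (SBP) and flux differencing, for systems \cite{FC,ChS,Chan}. The construction of Chan \cite{Chan} allows general quadrature rules. The experiments in \cite{Chan} compute shocks with interface dissipation alone, but the analysis there assumes that the solution stays in the physical state space, and does not address convergence.

Error estimates for entropy stable schemes are now available when the solution is smooth \cite{WDZ,Ran,CLS}. In the presence of shocks, convergence results for high order methods add a shock capturing or damping term \cite{JJS,HM,WS}, or assume uniform bounds and give measure-valued or dissipative limits \cite{HM,LO}. The stability theory of discrete shock profiles \cite{Mic} concerns perturbations of a single wave.

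For systems of two equations, first order schemes converge along subsequences by compensated compactness \cite{DiP,DCL}. This requires a maximum norm bound, which comes from invariant regions \cite{CCS}. An unlimited DG method has no invariant regions, since it overshoots each shock by a fixed fraction of the jump. Already for the hyperviscous Burgers equation, the convergence proof of \cite{Tad} takes boundedness as a hypothesis. To our knowledge, no unconditional convergence theorem for general data is available for an unlimited high order DG method applied to gas dynamics.

This work proves such a theorem for data of small oscillation. The main step is a counterpart for the DG method of the amplitude bound of Glimm and Lax \cite{GL,BCM}. The difficulty is the number of scales. At each scale between the domain and the mesh, a solution of small amplitude is close to two decoupled Burgers waves, but there are $|\log h|$ dyadic scales over which the errors could accumulate. We show that they do not.

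The paper is organized as follows. Section~\ref{sec:main} states the results. Section~\ref{sec:ent} derives local entropy estimates, and Section~\ref{sec:HL} uses them to compare each wave family with a Hopf--Lax solution. Section~\ref{sec:layer} treats the scale of a discrete shock layer. Section~\ref{sec:halve} rules out accumulation across scales, and Section~\ref{sec:proofs} completes the proofs.

\section{Entropy stable DG methods for systems of two conservation laws}\label{sec:main}

\subsection{Mathematical assumptions}
We consider
\begin{equation}\label{eq:pde}
u_t+f(u)_x=0,\qquad u(t,x)\in\mathbb R^2,\quad x\in\mathbb R,
\end{equation}
near a constant state $u_*$. Periodic problems are included.

\begin{assumption}\label{as:sys}
Near $u_*$, the flux is smooth and there is a smooth entropy $U$ with $U''>0$. The eigenvalues $\lambda_1<\lambda_2$ of $f'$ are nonzero. There are coordinates $(w,z)$ whose gradients are left eigenvectors for $\lambda_1$ and $\lambda_2$, with dual right eigenvectors $e_1,e_2$, such that
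\[
\partial_w\lambda_1>0>\partial_z\lambda_2,\qquad e_2^Tw''e_2<0,\qquad e_1^Tz''e_1<0 .
\]
\end{assumption}
The first pair of inequalities is genuine nonlinearity. The second says that the superlevel sets of the Riemann invariants $w$ and $z$ are strictly convex.

For isentropic gas dynamics with density $\varrho$, velocity $\mathsf u$ and sound speed $c(\varrho)$, take $w,z=\pm\mathsf u-\int c/\varrho\,d\varrho$. Assumption~\ref{as:sys} then holds whenever $\varrho_*>0$, $(\varrho c)'>0$ and $|\mathsf u_*|\ne c_*$. This covers $p=\varrho^\gamma$ for all $\gamma\ge1$, and the shallow water equations. It also holds for the $p$-system with $p'<0<p''$.

\subsection{The semi-discrete scheme}
Let $u_h$ be a piecewise polynomial of degree $N\ge1$ on a uniform mesh of size $h$. On a cell $I$, let $x_i$ run over the volume quadrature points and the two endpoints, and let $\Pi$ be the quadrature-based projection onto $P^N$. The entropy-projected conservative variables are $\tilde u=(U')^{-1}(\Pi U'(u_h))$. The scheme of \cite{Chan} is
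\begin{equation}\label{eq:dg}
\frac{d}{dt}\int_Iu_hp+\sum_{i,j}Q_{ij}\big(p(x_i)-p(x_j)\big)f_S\big(\tilde u(x_i),\tilde u(x_j)\big)+pf^*\big|_{\partial I}=0,\qquad p\in P^N,
\end{equation}
with $f^*=f_S(\tilde u^-,\tilde u^+)-\frac\alpha2(\tilde u^+-\tilde u^-)$. Here $Q$ is the decoupled SBP operator. We use two of its properties, both shown in \cite[Section 3]{Chan}. First, $Q+Q^T={\rm diag}(0,\dots,0,-1,1)$. Second, $Q$ maps the nodal values of $p\in P^N$ to the quadrature weights times $p'$ at volume points, and to zero at the endpoints.

\begin{assumption}\label{as:dg}
The quadrature has positive weights and is exact for degree $2N$. The flux $f_S$ is smooth, symmetric and consistent. The coefficient $\alpha=\alpha(\tilde u^-,\tilde u^+)$ is positive and Lipschitz.
\end{assumption}
This includes all Gauss rules with at least $N+1$ points, smooth entropy conservative fluxes, and the local Lax--Friedrichs coefficient.

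\begin{theorem}\label{thm:bound}
Under Assumptions~\ref{as:sys} and \ref{as:dg} there are $\delta_0,C_*>0$, independent of $h$, with the following property. If $\delta=\|u_h(0)-u_*\|_{L^\infty}\le\delta_0$, then \eqref{eq:dg} has a unique global solution, and
\[
\|u_h(t)-u_*\|_{L^\infty}\le C_*\delta\qquad\text{for all }t\ge0 .
\]
\end{theorem}

\begin{theorem}\label{thm:conv}
Let $\|u_0-u_*\|_{L^\infty}$ be sufficiently small, and let $u_h(0)$ be the $L^2$ projection of $u_0$. Every sequence $h\to0$ has a subsequence along which $u_h$ converges in $L^p_{\rm loc}([0,\infty)\times\mathbb R)$, for all $p<\infty$, to a bounded weak solution of \eqref{eq:pde} with data $u_0$ which satisfies the entropy inequality for $U$.
\end{theorem}

\section{Local entropy estimates}\label{sec:ent}

\subsection{Notation}
We rescale $t$ and $x$ so that $h=1$, write $u=u_h$, and set $k=N+1$. Until Section~\ref{sec:proofs} we assume that, up to the times considered, $u$ takes values in the ball of small radius $A_0$ around $u_*$. \emph{Base states} $\ub$ lie in this ball, and \emph{amplitudes} satisfy $0<A\le A_0^{1/2}$. Constants $C,c$ and those implied by $\ls$ are independent of $u$, $\ub$, $A$ and all lengths. Terms written $o(\cdot)$ refer to $A_0\to0$.

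Bars on $\lambda_i$ and $\alpha$ denote values at $\ub$, and $u-\ub=u_1e_1(\ub)+u_2e_2(\ub)$. We put $\beta=\partial_w\lambda_1(\ub)$ and $\beta'=\partial_z\lambda_1(\ub)$. Reflection in $x$ exchanges the two families and preserves our assumptions, so statements for the first family also hold for the second.

We write $\av{g}_\rho(t,x)$ for the mean of $g(t,\cdot)$ over the interval of length $\rho$ centered at $x$. The length
\[
\ell=A^{-1/(2k-1)}
\]
will turn out to be the width of a discrete shock of amplitude $A$.

For $P=(t_P,x_P)$, the triangle $\Delta(P,T;l)$ and the strip $\Sigma_i(P,T;l)$ consist of the points $(t_P-s,x)$ with $0\le s\le T$ and, respectively,
\[
-\lb_2s-l\le x-x_P\le-\lb_1s+l,\qquad |x-x_P+\lb_is|\le l .
\]
We abbreviate $\Delta_A(P,T)=\Delta(P,T;AT)$. If $P'\in\Delta_A(P,T)$, then $\Delta_A(P',T')\subset\Delta_A(P,T+T')$. The \emph{box of side $l$ at $P$} is $[t_P-l,t_P]\times[x_P-l,x_P+l]$.

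\begin{definition}
A point $P$ is \emph{$(A,T)$-calm} around $\ub$ if $|u-\ub|\le A$ on $\Delta_A(P,T)$.
\end{definition}

Suppose $|u-\ub|\le A$ near a cell. Let $s_i$ be the least number such that $|\partial_x^mu_i|\le As_i^m$ on the cell for $1\le m\le N$, and the jumps at both ends satisfy $|[\partial_x^mu_i]|\le As_i^k$ for $0\le m\le N$. Set
\[
d_i=As_i^k,\qquad s=s_1+s_2,\qquad d=d_1+d_2,
\]
and let $j_i^2$ be the sum of $[u_i]^2$ over the two ends. These are piecewise constant in $x$. We have $s\ls1$, and $d$ is at most a constant times the oscillation of $u$ on the three nearest cells.

\subsection{The flux defect}
\begin{lemma}\label{lem:flux}
We have $u_t+F_x=0$, where $F=f(u)+E$ is a continuous piecewise polynomial of degree $k$. On each cell, with $x$ measured from its center,
\begin{equation}\label{eq:mom}
\Big|\int x^nE\Big|\ls A^2s^{2k-1-n}\quad(0\le n<N),\qquad E=E^{\rm lin}+O(Ad)\ \text{ in }C^k .
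\end{equation}
Here $E^{\rm lin}\in P^k$ is the defect of the scheme linearized at $\ub$. It is orthogonal to $P^{N-1}$ and satisfies $|E^{\rm lin}_i|\ls j_i$. At interfaces,
\[
F=\tfrac12\big(f(u^-)+f(u^+)\big)-\tfrac{\bar\alpha}2[u]+O(Ad).
\]
\end{lemma}
\begin{proof}
Define $F$ by $F_x=-u_t$ and $F=f^*$ at the left end. By \eqref{eq:dg}, $F=f^*$ at the right end, and $-\int p'F$ equals the double sum in \eqref{eq:dg}.

The $n$th derivative of a smooth function of $u$ is $O(As^n)$ for $n\ge1$, and $O(A^2s^n)$ for $n>N$. Hence $\Pi U'(u)-U'(u)$ and $\tilde u-u$ are $O(A^2s^k)$, and smooth functions of $\tilde u$ obey the same derivative bounds. Since $f_S$ differs quadratically from the arithmetic mean, the interface formula follows.

If $a,b$ are polynomials with $\deg a+\deg b\le2N+1$, one of them lies in $P^N$. The two properties of $Q$ then give $\sum Q_{ij}a(x_i)b(x_j)=\int ab'$. Take $p=x^{n+1}$ and expand $f_S(\tilde u(x),\tilde u(y))$ in a Taylor series. We obtain
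\[
\int x^n\big(F-f(\tilde u)\big)=O(A^2s^{2k-1-n}).
\]
Up to $O(A^4s^{2k})$, the difference $f(\tilde u)-f(u)$ is a smooth function of $u$ times $\Pi U'(u)-U'(u)$. Expand that function to degree $N-n$. The remainder contributes $O(A^3s^{2k-n})$. The term of degree $m$ contributes $O(s^m)$ times the quadrature error for $x^{n+m}U'(u)$, which is $O(A^2s^{2k-1-n-m})$. This proves the moment bounds.

Finally, $E$ is within $O(A^2s^k)$ of $P^k$, and an element of $P^k$ is determined by $N$ moments and two endpoint values.
\end{proof}

\subsection{Interface jumps control all derivatives}
An \emph{$l$-cutoff}, $l\ge1$, is a function $\chi=\vartheta^{2k}$, where $0\le\vartheta\le1$ has Lipschitz constant $O(1/l)$ in $(t,x)$. Let $Z$ be the $l$-neighborhood of $\{0<\vartheta<1\}$.

\begin{lemma}\label{lem:hypo}
If $|u-\ub|\le A$ within distance $4$ of the support of $\chi$, then over any time interval of length at least one,
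\[
\iint\chi d_i^2\ls\iint\chi\,(j_i^2+A^2d^2)+A^2l^{-2k}|Z| .
\]
\end{lemma}
\begin{proof}
Let $J_m=[\partial_x^mu_i]$ at an interface, so that $J_k=0$. Differentiating the equation on both sides and using Lemma~\ref{lem:flux} gives
\[
\dot J_m+\lb_iJ_{m+1}=O(j_i+Ad),\qquad0\le m\le N,
\]
where the right side involves the two adjacent cells. Since $\lb_i\neq0$, this linear system is observable from $J_0$. Thus $\int|J|^2dt\ls\int(j_i^2+A^2d^2)\,dt$ on time intervals of length between $1$ and $2$. A bounded shift changes $\chi$ by at most a constant factor plus $Cl^{-2k}1_Z$, so this estimate can be summed with weight $\chi$.

It remains to bound $d_i$ by $J$. We use a pointwise interpolation inequality of the type in \cite{MS}. Suppose that $|\partial_x^mu_i|=As_i^m$ somewhere in a cell, since otherwise $d_i\le|J|$. Let $R=C_1/s_i$, and let $\hat J$ be the mean of $|J|$ over the window of radius $R$. On this window, $u_i$ differs from the polynomial of the cell by $O(R^k\hat J)$. Markov's inequality gives $As_i^m\ls R^{-m}(A+R^k\hat J)$. For large $C_1$ this implies $d_i\ls\hat J$.

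If $R\le c(\vartheta l+{\rm dist}(x,Z))$, then $\vartheta$ is comparable to its central value on the window. So $\vartheta^kd_i$ is bounded by the maximal function of $\vartheta^k|J|$. Otherwise $\vartheta^kd_i\ls A(l+{\rm dist}(x,Z))^{-k}$. The Hardy--Littlewood inequality concludes the proof.
\end{proof}

\subsection{Entropy balance}
Let $(\phi,\psi)$ be a smooth entropy pair. The Hessian $\phi''$ is diagonal in the basis $e_1,e_2$. Let $\chi$ be Lipschitz, compactly supported in $x$ and smooth in $x$ on each cell, and let $\chi_m$ be the cellwise maximum of $|\partial_x^m\chi|$. Define the entropy production
\[
\cP_\phi[\chi]=\frac d{dt}\int\chi\phi(u)-\int\big(\chi_t\phi(u)+\chi_x\psi(u)\big).
\]

\begin{lemma}\label{lem:bal}
With the derivatives of $\phi$ evaluated at $\ub$,
\begin{gather*}
\cP_\phi[\chi]=-\frac{\bar\alpha}2\sum_{\rm interfaces}\chi\,[u]^T\phi''[u]+O\Big(A\int\chi_0d^2+\sum_{m=1}^k\int\chi_m\mathcal E_m\Big),\\
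\mathcal E_m=A^2(|\phi'|+A)s^{2k-m}+A^2\sum_i|\partial_i^2\phi|\,s_i^{2k-m}+1_{m=k}\sum_i|\partial_i\phi|\,d_i\ls d .
\end{gather*}
For affine $\phi$, the term containing $\chi_0$ is absent.
\end{lemma}
\begin{proof}
On each cell, $\phi(u)_t+\psi(u)_x=-\phi'(u)E_x$. Integration by parts gives
\[
\cP_\phi[\chi]=\sum_{\rm interfaces}\chi\big([\psi]+[\phi'E]\big)+\sum_I\int_I(\chi\phi'(u))_xE .
\]
Insert the interface formula of Lemma~\ref{lem:flux}, and use $[\psi]-\frac12(\phi'(u^-)+\phi'(u^+))[f]=O(|[u]|^3)$. This gives the first term, with error $O(A\chi_0d^2)$.

In a cell, expand $(\chi\phi'(u))_x$ to degree $N-1$. The moment bounds \eqref{eq:mom} apply to the polynomial part. The remainder contributes at most $C\sum_i\sup|\partial_x^k(\chi\partial_i\phi(u))|\,(d_i+Ad)$. Now write $\partial_i\phi(u)=\partial_i\phi+\partial_i^2\phi\,u_i+O(A^2)$, where the $n$th derivative of the last term is $O(A^2s^n)$, and apply the Leibniz rule.
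\end{proof}

We use three families of entropies, depending smoothly on a state with Riemann invariants $(\xi,\zeta)$. Entropies solve $(\lambda_1\phi_w)_z=(\lambda_2\phi_z)_w$. Let $g>0$ solve
\[
(\lambda_1-\lambda_2)g'+\partial_z\lambda_1\,g=0\quad\text{on }w=\xi,\qquad g(\zeta)=1 .
\]
Solving the Goursat problem on $\{w=\xi\}\cup\{z=\zeta\}$ gives pairs $(\phi_n,\psi_n)$, $n=0,1,2$, with
\begin{equation}\label{eq:ents}
\phi_n=g(z)\frac{(w-\xi)^n}{n!}+O(|w-\xi|^{n+1}),\qquad\lambda_1\phi_n-\psi_n=\int_\xi^w\partial_w\lambda_1\,\phi_n\,dw .
\end{equation}
We choose $\phi_1(w,\zeta)=(w-\xi)-C(w-\xi)^2$ with $C$ large. By the convexity condition in Assumption~\ref{as:sys}, $\phi_1$ is then uniformly concave in $u$. Unless stated otherwise, $(\xi,\zeta)$ are the Riemann invariants of $\ub$.

\begin{lemma}\label{lem:energy}
Let $l\ge\ell$. Let $\chi=\vartheta^{2k}$ be an $l$-cutoff as in Lemma~\ref{lem:hypo}, with $|\partial_x^m\vartheta|\ls l^{-m}$, $\chi_t+\lb_i\chi_x\le0$, and support of width at most $W$, where $W\ge l$. Let $G=G(x-\lb_it)$ satisfy $|G^{(m)}|\ls Al^{-m}$. Then for $t_1-t_0\ge1$,
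\begin{equation}\label{eq:energy}
\int\chi(u_i-G)^2\Big|_{t_1}+\iint\chi d_i^2\ls\int\chi(u_i-G)^2\Big|_{t_0}+A\iint\chi d^2+A^3W\Big(1+\frac{t_1-t_0}l\Big).
\end{equation}
In particular, if $P$ is $(A,T)$-calm and $AT\ge C\ell$, then
\begin{equation}\label{eq:D}
\iint_{\Delta(P,T;AT/2)}d^2\ls A^2T,\qquad\iint_{\Sigma}d_i^2\ls A^3T
\end{equation}
for every strip $\Sigma$ of the $i$th family, of width $O(AT)$, contained in $\Delta(P,T;AT/4)$.
\end{lemma}
\begin{proof}
For $i=1$ we have $\phi_2=u_1^2/2+O(A^3)$ and $\psi_2-\lb_1\phi_2=O(A^3)$. Apply Lemma~\ref{lem:bal} to $\phi_2$ with $\chi$, and to $u_1$ with $\chi G$. Since $\chi_m\ls l^{-m}(\vartheta+1/l)^{2k-m}$, Young's inequality bounds the error integrands by
\[
\eta\chi d_1^2+CA\chi d^2+C_\eta A^2l^{-2k}
\]
for any $\eta>0$. Also $A^2l^{-2k}\le A^3/l$. Lemma~\ref{lem:hypo} now gives \eqref{eq:energy}.

Next take $G=0$, $l=AT/8$, and let $\vartheta$ be a decreasing function of $x-\lb_1t$ times an increasing function of $x-\lb_2t$. This choice is allowed for both $i$. Adding the two inequalities and absorbing $A\iint\chi d^2$ gives the first bound in \eqref{eq:D}. The second follows with $\vartheta=\vartheta(x-\lb_it)$.
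\end{proof}

\section{Approximation by Hopf--Lax solutions}\label{sec:HL}

\subsection{A scalar stability lemma}
The next lemma quantifies the fact that one entropy selects the entropy solution of Burgers' equation. Testing with a truncated potential is the idea of De~Lellis, Otto and Westdickenberg \cite{DOW}. See \cite{LaO} for another quantitative version.

\begin{lemma}\label{lem:scalar}
Let $L$ be large in terms of $C_1$. On $[0,1]\times[-L,L]$, let $\Phi^h$ be Lipschitz, and let $v^h=\Phi^h_y$, $e$ and $q$ be bounded by $C_1$. Suppose that $\Phi^h_t+(v^h)^2/2$, $e-(v^h)^2/2$ and $q-(v^h)^3/3$ have $L^1$ norm at most $\eta$, and that
\[
-\iint(e\chi_t+q\chi_y)\le\eta(\|\chi\|_\infty+\|\chi_y\|_\infty)
\]
for all Lipschitz $\chi\ge0$ vanishing on the boundary. Extend $\Phi^h(0,\cdot)$ by constants and let
\[
\Phi(t,y)=\min_{y'}\Big(\Phi^h(0,y')+\frac{(y-y')^2}{2t}\Big),\qquad v=\Phi_y .
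\]
Then $|\Phi^h-\Phi|\ls\eta^{1/14}$ for $|y|\le L/2$, and $\int_{1/2}^1\int_{|y|\le L/4}(v^h-v)^2\ls\eta^{1/14}$.
\end{lemma}
\begin{proof}
Averaging over bands of width $\sqrt\eta$ gives $|\Phi^h(t,y)-\Phi^h(t',y)|\ls|t-t'|+\sqrt\eta$. Along a line of slope $p$, the derivative of $\Phi^h$ is at most $p^2/2$ plus the $L^1$ error. The same averaging therefore gives $\Phi^h\le\Phi+C\sqrt\eta$.

For the lower bound, fix $(t_0,y_0)$ and put
\[
\kappa=\eta^{1/14},\qquad\tau=t_0+\kappa-t,\qquad\Psi=-\frac{(y-y_0)^2}{2\tau},\qquad G=\Phi^h-\Psi+\kappa t-m_0 .
\]
Here $m_0$ is the minimum of $\Phi^h-\Psi$ at $t=0$, so $m_0\ge\Phi(t_0,y_0)-C\kappa$. For $t\le t_0$ we have $G\ge0$ at $t=0$ and at $|y-y_0|=L/4$. On the enclosed rectangle let $H=\max(-G,0)$, $p=G_y$ and $\tilde e=p^2/2+\kappa$. Up to the assumed errors,
\[
\tilde e_t+(\Psi_y\tilde e+p^3/3)_y\le\tilde e/\tau,\qquad G_t+\Psi_yG_y=\kappa-p^2/2 .
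\]
Test the inequality with $(t_0-t)H$. Since $\tilde e(\kappa-p^2/2)+p^4/3=\kappa^2+p^4/12\ge0$, we obtain
\[
\iint\tilde eH\,\frac\kappa\tau\ls\eta\kappa^{-4},\qquad\text{hence}\qquad\iint H\ls\eta\kappa^{-6}=\kappa^8 .
\]
If $H(t_0,y_0)\ge C\kappa$, then $H\ge\kappa$ on a box of side $c\kappa^3$, which is impossible for small $\kappa$. Thus $\Phi^h(t_0,y_0)\ge\Phi(t_0,y_0)-C\kappa$.

Finally, write $(v^h-v)^2=((v^h)^2-v^2)-2v(v^h-v)$ and integrate against a cutoff in $y$. The first term is $-2(\Phi^h-\Phi)_t$ up to $O(\eta)$. In the second, integrate by parts and use that $v(t,\cdot)$ has locally bounded variation for $t\ge1/2$.
\end{proof}

\subsection{Characteristic tubes}
Fix large constants $K_0\gg K_1$. A \emph{$1$-tube} of height $T$ at $P$ is the strip $\Sigma_1(P,T;K_0AT)$, provided that all its points are $(A,T/K)$-calm. We take $K=1$ except in Section~\ref{sec:proofs}, and constants may depend on $K$. The tube exists if $P$ is $(A,2K_0T)$-calm.

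In a tube we use the coordinates and unknowns
\[
\hat t=1+\frac{t-t_P}T,\qquad\hat x=\frac{x-x_P-\lb_1(t-t_P)}{AT},\qquad\hat w=\frac{\beta u_1}A,\qquad\hat z=\frac{\beta'u_2}A,
\]
and drop the hats on $t$ and $x$. In these coordinates the first characteristic speed is $\hat w+\hat z+O(A)$. An overline denotes mollification in $x$ at the physical scale $\ell$.

\begin{proposition}\label{prop:HL}
There is $\theta\in(0,1/100)$ such that the following holds in a $1$-tube when $\nu=\ell/(AT)$ is small. Let $\eps=(A+\nu)^\theta$. There are a Hopf--Lax solution $\Phi$ with $v=\Phi_y=O(1)$, and a Lipschitz function $Y$ with $Y(1,0)=0$, such that for $0\le t\le1$ and $|x|,|x'|\le K_1$,
\begin{gather}
Y_x=1+O(A),\qquad Y_t=-\overline{\hat z}+O(\eps^2),\label{eq:Y}\\
\int_{x'}^{x}\hat w(t,\cdot)=\Phi(t,Y(t,x))-\Phi(t,Y(t,x'))+O(\eps^2).\label{eq:pot}
\end{gather}
Moreover, $\int_{-1}^1\hat w(1,x)^2dx\ls\eps+\sup\{v^2:t\ge1/2,\ |y|\le K_1/2\}$.
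\end{proposition}
\begin{proof}
\emph{Step 1: tubes with little dissipation.} Let $\eta_0=(A^2T)^{-1}\iint d^2$, integrated over the tube. We first prove the statement with errors $(\eta_0+A+\nu)^c$.

The density $1+\beta'u_2/(\lb_2-\lb_1)$ is conserved. Let $Y$ be the potential of its mollification. By Lemma~\ref{lem:flux}, the mollified defect is $O(A/\ell+A^2)$ pointwise, and \eqref{eq:Y} follows.

By \eqref{eq:ents}, suitable multiples of $\phi_1$ and $\phi_2$ have, up to $O(A)$, the rescaled densities and fluxes
\[
\big(\hat w,\ \hat w^2/2+\hat z\hat w\big),\qquad\big(\hat w^2/2,\ \hat w^3/3+\hat z\hat w^2/2\big).
\]
Let $(a_n,b_n)$, $n=1,2$, be their mollifications. By \eqref{eq:D}, the means of $(\ell s_1)^{2k}$ and $(\ell s)^{2k}$ over the tube are $O(\nu)$ and $O(\nu/A)$.

Apply Lemma~\ref{lem:bal} to the mollification of a Lipschitz function $\chi$. Its $m$th physical derivative is $O(\ell^{1-m}\|\chi_x\|_\infty/(AT))$. After rescaling, the terms $\mathcal E_m$ contribute $\|\chi_x\|_\infty$ times the means of $(\ell s_1)^n+A(\ell s)^n$ with $k\le n<2k$. These means are $O(\nu^{1/2}+A^{1/2k})$. The remaining terms are $O(\eta_0\|\chi\|_\infty)$, except for the interface term of $\phi_2$, which is nonpositive. Also $|\hat w-\overline{\hat w}|$, and the oscillation of $\hat w$ at scale $\ell$, have mean $O(\nu^{1/2k})$.

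Let $\Phi^h$ be a potential with $\Phi^h_x=a_1$, normalized so that $\Phi^h_t+b_1$ integrates to zero against a fixed smooth probability density. By duality, $\Phi^h_t+b_1$ is small in $L^1$. In the coordinates $(t,y)=(t,Y)$, a density $a$ and flux $b$ become $a/Y_x$ and $b+aY_t/Y_x$. By \eqref{eq:Y}, the terms containing $\hat z$ cancel. Lemma~\ref{lem:scalar} applies and gives \eqref{eq:pot}. It also gives
\[
\int_{1/2}^1\int\big(\hat w-v(t,Y)\big)^2\ls\eta:=(\eta_0+A+\nu)^c .
\]

Choose $t_0\in[1-2\sqrt\eta,1-\sqrt\eta]$ at which the inner integral is $O(\sqrt\eta)$. Apply \eqref{eq:energy} from time $t_0$, with $l=\eta^{1/4}AT$ and with $G$ the mollification of $Av(t_0,Y)/\beta$ at scale $l$. Since $v(t_0,\cdot)$ has bounded variation, the right side is $O(\eta^{1/4}A^3T)$. This proves the last assertion of the proposition. It also shows that, in physical units,
\begin{equation}\label{eq:last}
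\iint d_1^2\ls\eta^{1/4}A^3T\qquad\text{over the region }\hat t\ge1-\sqrt\eta,\ |\hat x|\le1 .
\end{equation}

\emph{Step 2: every tube has little dissipation.} By \eqref{eq:D}, $d_1$ contributes $O(A)$ to $\eta_0$. To treat $d_2$, cover the tube by $O(1/A)$ boxes of side comparable to $AT$. Place each box at the top of a $2$-tube of height $cT$.

The two families are transversal, so these $2$-tubes have bounded overlap. By \eqref{eq:D}, their union carries $\iint d^2\ls A^2T$. Hence all but $O(A^{-1/2})$ of them have $\eta_0\le A^{1/2}$. For these, \eqref{eq:last} for the second family bounds $\iint d_2^2$ over the box by $(A+\nu)^cA^3T$. Each remaining box contributes $O(A^3T)$ by \eqref{eq:D}. Summing gives $\eta_0\ls(A+\nu)^c$.
\end{proof}

We use standard properties of Hopf--Lax solutions: the maximum principle for $v$, the bound $v_y\le1/t$, and the bound
\begin{equation}\label{eq:char}
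|v(t,y)-p|\ls|y-y(t)|/\min(t,1-t)
\end{equation}
near a minimizing line $y(t)$ of slope $p$.

\begin{lemma}\label{lem:chain}
Let $P$ be $(A,T)$-calm, let $C\ell\le\rho\le\rho_1$, and suppose that $T_1=\rho_1A^{-1}(A+\ell/\rho_1)^{-\theta}\le cT$. Then $\av{u_i}_\rho(P)$ lies within
\[
CA\big(A^\theta\log(2\rho_1/\rho)+(\ell/\rho)^\theta\big)
\]
of the interval spanned by the values of $\av{u_i}_{\rho_1}$ on $\Sigma_i(P,CT_1;CAT_1)$.
\end{lemma}
\begin{proof}
Let $\eps'=(A+\ell/\rho)^\theta$ and use the tube of height $\rho/(A\eps')$, for which $\eps\le\eps'$. The averaging interval has rescaled length $\eps'$. By \eqref{eq:pot}, the mean of $\hat w$ on it is within $C\eps'$ of a mean of $v(1,\cdot)$. By \eqref{eq:char} and \eqref{eq:pot}, each value of $v(1,\cdot)$ is within $C\eps'$ of a mean of $\hat w(1/2,\cdot)$ over an interval of any prescribed length in $[\eps',2\eps']$. Iterate until the resolution is $\rho_1$. The heights grow geometrically, and the errors add up to the stated bound.
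\end{proof}

\section{The scale of the shock layer}\label{sec:layer}

Lemma~\ref{lem:chain} loses accuracy at resolution $\ell$, where Gibbs oscillations occur. At this scale we compare the scheme with a hyperviscous equation.

\subsection{The linearized scheme}
By Lemma~\ref{lem:flux},
\begin{equation}\label{eq:duh}
\partial_tu_i=\mathcal L_iu_i-\partial_xn_i,\qquad n_i=O(A^2),\qquad n_1=\tfrac\beta2u_1^2+O(A|u_2|+Ad+A^3),
\end{equation}
where $\mathcal L_i$ is the DG operator for advection with speed $\lb_i$, and $n_i$ is a continuous piecewise polynomial. We recall the spectrum of $\mathcal L_i$, which is studied in detail in \cite{Ain}.

For a normalized Bloch eigenfunction with wavenumber $\kappa\in[-\pi,\pi]$ and eigenvalue $\omega$, the energy identity gives $-{\rm Re}\,\omega\approx|J_0|^2$. The jump equations of Lemma~\ref{lem:hypo} give $|J|\ls|J_0|$. Thus ${\rm Re}\,\omega<0$, except for the simple eigenvalue $0$ at $\kappa=0$.

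On the branch through that eigenvalue, $k$th differences of cell means give $|\kappa|^k\ls|J|$. Testing with $e^{-{\rm i}\kappa x}$ and using $E^{\rm lin}\perp P^{N-1}$ gives $|\omega+{\rm i}\lb_i\kappa|\ls|\kappa|^k|J|$. Hence $|J|\approx|\kappa|^k$, and by conjugation symmetry
\[
\omega=-{\rm i}\lb_i\kappa-\mu\kappa^{2k}+O(\kappa^{2k+1}),\qquad\mu>0 .
\]
The eigenfunctions of $\mathcal L_i$ and of its adjoint are plane waves up to $O(\kappa^2)$.

Fourier inversion and integration by parts, as in \cite{Tho}, bound the kernel of $e^{t\mathcal L_i}\partial_x^m$, $m=0,1$, by
\begin{equation}\label{eq:kernel}
C_n\,\sigma^{-1-m}\big(1+|x-x'-\lb_it|/\sigma\big)^{-n},\qquad\sigma=(1+t)^{1/2k},
\end{equation}
for every $n$. In the moving frame and after parabolic rescaling, these kernels converge in $L^1$ to those of $e^{-t\mu(-\partial^2)^k}\partial^m$.

\subsection{From averages to point values}
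\begin{lemma}\label{lem:layer}
For every $C_1$ there is $n$ with the following property. Suppose that $A\le n^{-3}$, that $|u-\ub|\le A$ on $\Delta(P,n\ell/A;1/A)$, and that
\[
|\av u_{L\ell}-\ub|\le(1/n+C_1L^{-\theta})A\quad\text{on }\Delta_A(P,n\ell/A)\quad\text{for }1\le L\le n .
\]
Then $|u(P)-\ub|\le A/2$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples with $n\to\infty$. We may assume that the base states converge and that $|u_1(P)|\ge cA$. Note that $\ell/A=\ell^{2k}$, and use the tube coordinates of height $\ell/A$, with the origin of time at $P$.

By \eqref{eq:duh} and \eqref{eq:kernel}, the region outside the triangle contributes $o(A)$ to Duhamel's formula. The same formula shows that each $u_i/A$ is asymptotically equicontinuous in the tube coordinates of its own family. Along a subsequence, $\hat w$ converges locally uniformly to a bounded function $v$ on $(-\infty,0]\times\mathbb R$, with $v(0,0)\neq0$.

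By \eqref{eq:D}, $d/A\to0$ in $L^2_{\rm loc}$. The same holds for $u_2/A$. Indeed, in a $2$-tube of height $\sqrt n\,\ell/A$, the Hopf--Lax slope is one-sided Lipschitz and has vanishing local means, so it tends to zero for $t\ge1/2$. By the last assertion of Proposition~\ref{prop:HL}, the mean of $(u_2/A)^2$ over spatial intervals of length $\sqrt n\,\ell$ tends to zero. Over times $O(\sqrt n\,\ell)=o(\ell/A)$, equicontinuity shows that $u_2$ is transported with speed $\lb_2$ up to $o(A)$. So the same holds for time averages along lines of speed $\lb_1$.

Passing to the limit in Duhamel's formula gives
\[
v_t+vv_y+\mu(-\partial_y^2)^kv=0 .
\]
The means of $v$ over intervals of length $L\ge1$ are $O(L^{-\theta})$. Lemma~\ref{lem:liou} in the appendix gives $v(0,\cdot)=0$, a contradiction.
\end{proof}

\section{A local estimate which is uniform in the number of scales}\label{sec:halve}

\begin{proposition}\label{prop:halve}
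There is $\eps_0>0$ such that the following holds for small $A_0$. Let $P$ be $(A,T)$-calm around $\ub$, with $T\ge A^{-3}$. Suppose that $|\av u_\rho-\ub|\le\eps_0A$ on $\Delta_A(P,T)$ for some $\rho\le A^2T$. Then $|u(P)-\ub|\le A/2$.
\end{proposition}

There is nothing to prove if $A\ge4A_0$. Replacing $\rho$ by a multiple, we may assume $\rho\ge A^2T/2$ on $\Delta_A(P,T/2)$. We will fix large exponents $M\ll M_0\ll M_1$.

If $T\le A^{-M_1}$, the logarithm in Lemma~\ref{lem:chain} is $O(|\log A|)$. That lemma and Lemma~\ref{lem:layer} then prove the proposition, for small $\eps_0$.

For larger $T$ we argue by induction on the dyadic size of $T$. \emph{In the rest of this section we assume Proposition~\ref{prop:halve}, for all amplitudes and base states, for heights at most half of the height under consideration.}

\subsection{Quiet points}
\begin{lemma}\label{lem:sup}
Let $P$ be $(A,T)$-calm, with $T\ge A^{-10}$. Let $A^{1+\theta/2}\le a\le A$ and $A^2T\le\rho\le cA^{1+\theta}T$. If $|\av{u_i}_\rho-c_i|\le a$ on $\Sigma_i(P,T;AT)$ for constants $c_1,c_2$, then $|u_i-c_i|\ls a$ on the box of side $A^4T$ at $P$.
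\end{lemma}
\begin{proof}
By Lemma~\ref{lem:chain}, $|\av{u_i}_{A^8T}-c_i|\ls a$ on the box of side $A^2T$. Take $\av u_{A^8T}(P)$ as the new base state, with amplitude $2A$. Let $n\approx|\log A|$ and $T'=cA^2T/n$. Apply Proposition~\ref{prop:halve} with height $T'$ at all points of $\Delta_{2A}(P,(2n-m)T')$, for $m=1,2,\dots$. Each step halves the amplitude. We reach $Ca/\eps_0$ within $n$ steps, and the last triangle contains the stated box.
\end{proof}

Let $T\ge A^{-20}$, so that $\eps\approx A^\theta$, and let $\sigma=A^{\theta/4}$ or $\sigma=A^{\theta/24}$. A point of an $i$-tube of height comparable to $T$ is \emph{$i$-quiet} if $t\ge\sigma$ and $v$ oscillates by at most $\sqrt\sigma$ on $[t-\sigma,t]\times[y-\sigma,y+\sigma]$, where $y=Y(t,x)$. Put $\theta_1=\theta/72$.

\begin{lemma}\label{lem:quiet}
\begin{enumerate}
\item[(a)] If $P'$ is quiet for both families, then $|u-u(P')|\ls\sqrt\sigma A$ on the box of side $A^5T$ at $P'$.
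\item[(b)] A curve of duration $T$ with speed $\lb_1+O(A)$, whose points are $(A,2K_0T)$-calm, is $2$-quiet outside a fraction $O(\sqrt\sigma)$ of the time.
\item[(c)] Let $P$ be $(A,C\rho/A)$-calm, with $\rho\ge A^{-20}$. Outside a fraction $A^{\theta_1}$ of the interval defining $\av u_\rho(P)$, its points $P'$ satisfy $|u-u(P')|\le A^{1+\theta_1}$ on the box of side $A^5\rho$ at $P'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:pot} and Lemma~\ref{lem:sup}, with height $c\sigma T$ and resolution $A^{1+3\theta/2}T$.

The function $v(1-2\sigma,\cdot)$ has bounded variation. By the maximum principle, the points with $t\ge1-\sigma$ which are not quiet therefore have $y$ in a fixed set of measure $O(\sqrt\sigma)$. This gives (c). For (b), split the curve into pieces of duration $cAT$ and place a $2$-tube at the top of each piece. The piece crosses that tube transversally, within its last time fraction $O(A)$.
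\end{proof}

\subsection{Backward characteristics}
We next construct discrete counterparts of the shock-free backward characteristics of Dafermos \cite{Daf}. For a Lipschitz curve $\gamma$ and $R\ge4$, define the cost
\[
c_R(t)=|\dot\gamma-\lambda_1(u(t,\gamma))|+\operatorname*{osc}_{|x-\gamma(t)|\le R}u(t,x).
\]
A subscript $\gamma$ denotes evaluation on the curve.

\begin{lemma}\label{lem:straight}
Let $\gamma$ pass through the top point of a $1$-tube of height $T\ge A^{-20}$. Suppose that the mean of $c_R$ for $R=A^{-4}$ is at most $\eta A$, where $A^{2\theta}\le\eta\ll1$. Put $y(t)=Y(t,\gamma(t))$ and $p=y(1)-y(0)$. Then
\[
\int_0^1(\hat w_\gamma-p)^2\ls\eta,\qquad|v(t,y)-p|\ls\frac{|y-y(t)|+\sqrt\eta}{\min(t,1-t)} .
\]
The mean of $\hat w(1,\cdot)$ over the interval of rescaled length $l\le1$ with right endpoint $\gamma(1)$ is at least $p-C(l+\eta/l)$.
\end{lemma}
\begin{proof}
Average $\Phi^h$ over a smooth bump of physical width $R/2$ centered at $\gamma$. By Lemma~\ref{lem:bal} with $\mathcal E_m\ls d$, the average of $\Phi^h_t+b_1$ has $L^1$ norm in time $O(\eta_0+R^{-1/2}/A)=O(\eta)$. On the bump,
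\[
\dot\gamma a_1-b_1=\hat w_\gamma^2/2+O(A+c_R/A).
\]
Together with \eqref{eq:Y}, this gives
\[
\Phi(1,y(1))-\Phi(0,y(0))=\tfrac12\int_0^1\hat w_\gamma^2+O(\eta),\qquad y(t)-y(0)=\int_0^t\hat w_\gamma+O(\eta).
\]
The left side of the first identity is at most $p^2/2$. This proves the first bound, and shows that $y(t)$ is within $C\sqrt\eta$ of the line $y_t=y(0)+pt$.

Apply the Hopf--Lax inequality from $(0,y(0))$ to $(t,y)$, and from $(t,y)$ to $(1,y(1))$. We get
\[
-\frac{(y-y_t)^2}{2(1-t)}-C\eta\le\Phi(t,y)-\Phi(0,y(0))-\frac{p^2t}2-p(y-y_t)\le\frac{(y-y_t)^2}{2t} .
\]
With $v_y\le1/t$ this gives the second bound. The upper inequality at $t=1$ and \eqref{eq:pot} give the last assertion.
\end{proof}

\begin{lemma}\label{lem:path}
There is $\alpha_0\in(0,1/80]$ such that every $(A,T)$-calm point $P$, with $T\ge A^{-20}$, is the endpoint of a backward curve of duration $cT$ and speed $\lb_1+O(A)$ satisfying
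\begin{equation}\label{eq:cost}
\int_{t_P-s}^{t_P}c_R\,dt\ls s^{1-\alpha_0}+R^{20}+A^{-2}\qquad(s\le cT,\ 4\le R\le cAT).
\end{equation}
We call such a curve a \emph{$1$-characteristic}.
\end{lemma}
\begin{proof}
Fix a large $R$. For $AT\ge R^2$, let $\Gamma(A,T)$ be the least number such that from every $(A,4K_0T)$-calm point there is a backward curve of duration $T$, with speed within $C_2A$ of $\lb_1$ and mean cost arbitrarily close to $\Gamma(A,T)$ or below. Straight lines give $\Gamma\le C_3A$.

Suppose that $A\ge R^{-1/4}$ and $T\ge R^8$. Let $y(t)$ be a minimizing line for $\Phi$ ending at $(1,0)$, and define $\gamma$ by $Y(t,\gamma)=y(t)$. Take $\sigma=A^{\theta/4}$. By \eqref{eq:char} and Lemma~\ref{lem:quiet}(b), $\gamma$ is quiet for both families outside a fraction $O(\sqrt\sigma)$ of the time. At quiet times, Lemma~\ref{lem:quiet}(a) and \eqref{eq:Y} give $c_R\ls\sqrt\sigma A$. Hence
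\begin{equation}\label{eq:base}
\Gamma(A,T)\ls A^{1+\theta/8} .
\end{equation}

Now let $T\ge R^{10}$ and $T'=A^6T$. Build a curve backward from pieces of duration $T'$. Each piece is nearly optimal for $\Gamma(A,T')$. When its starting point is $(A^{1+\theta_1},4K_0T')$-calm around some base state, we use instead a piece which is nearly optimal for $\Gamma(A^{1+\theta_1},T')$, if that is smaller.

By \eqref{eq:base}, the resulting curve satisfies Lemma~\ref{lem:straight} with $\eta=A^{\theta/12}$. It is therefore quiet for both families, with $\sigma=A^{\theta/24}$, outside a fraction $O(\sqrt\sigma)$ of the time. By Lemma~\ref{lem:quiet}(a), the second option is available after each piece which contains a quiet point. Thus
\[
\Gamma(A,T)\le A^{\theta_1}\Gamma(A,A^6T)+\Gamma(A^{1+\theta_1},A^6T).
\]
Use the trivial bound when $A<R^{-1/4}$ or $T<R^{10}$. Induction on $T$ then gives
\[
\Gamma(A,T)\le C_3R^{-1/4}\prod_{m\ge0}\big(1-A^{\theta_1(1+\theta_1)^m}\big)^{-1}+C_3A\,(R^{10}/T)^{\theta_1/12} .
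\]
The product is at most $2$. For $T=R^{20}$ the right side is $O(T^{-\alpha_0})$.

To finish, start from $P$ with a straight piece of duration $A^{-2}$, and continue with such curves of doubling durations. Since $c_R$ increases with $R$, we obtain \eqref{eq:cost}.
\end{proof}

We now return to Proposition~\ref{prop:halve} with $T>A^{-M_1}$, and put $\rho_0=A^{-M_0}$. In the next two lemmas, the constant multiplying $\eps_0$ does not depend on $\eps_0$.

\subsection{Lower bounds for the Riemann invariants}
\begin{lemma}\label{lem:lower}
On $\Delta_A(P,AT)$ we have $\av{u_i}_{\rho_0}\ge-C\eps_0A-o(A)$ for $i=1,2$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a $1$-characteristic from the right endpoint of the averaging interval. We show that $w$ cannot decrease along $\gamma$, up to errors which are summable over dyadic scales.

\emph{Step 1: a lens estimate.} Consider backward times in $[s,4s]$, where $s\ge\rho_0$. Use the entropies \eqref{eq:ents} with any level $\xi=w(\ub)+O(A)$, and let $L$ be a primitive of
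\[
\dot L=(\lambda_1\phi_0-\psi_0)(u_\gamma)=(\beta+O(A))(w_\gamma-\xi).
\]
We claim that, for $t_1<t<t_2$ in this range,
\begin{equation}\label{eq:hump}
L(t)\le\max(L(t_1),L(t_2))+Cs^{1-\alpha_0/4} .
\end{equation}

Normalize the maximum to zero. Let $R=s^{\alpha_0/4}$, let $b\in[0,\sqrt s]$, and set
\[
S(t,x)=L(t)-b-\int_x^{\gamma(t)}\phi_0(u)\,dx' .
\]
Define the lens $\mathcal D$ and the band $\mathcal B$ by
\[
\mathcal D=\{S>0,\ x<\gamma\},\qquad\mathcal B=\{x\le\gamma,\ |S|\le CR\}\cup\{|x-\gamma|\le CR\} .
\]
Use \eqref{eq:cost} for the second part of $\mathcal B$. For the first part, use \eqref{eq:D} and choose $b$ among $c\sqrt s/R$ values which give disjoint bands. Then $\iint_{\mathcal B}d^2\ls s^{1-\alpha_0/2}$. By Lemma~\ref{lem:bal},
\[
S_x=\phi_0(u),\qquad S_t=-\psi_0(u)+O\Big(c_R+d^*+\int_x^\gamma d^2\Big),
\]
where $d^*$ is the maximum of $d$ on the cells near $x$.

Let $\Theta$ be a smooth increasing step from $0$ to $1$ on $[0,1]$, and put $\chi=\Theta(S/R)\,\Theta((\gamma-x)/R)$. It vanishes at times $t_1$ and $t_2$, so
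\[
\iint(\chi_t\phi_1+\chi_x\psi_1)+\int\cP_{\phi_1}[\chi]\,dt=0 .
\]
There are three contributions.
\begin{itemize}
\item The derivative of the first factor of $\chi$ multiplies $\phi_0\psi_1-\psi_0\phi_1$, up to the error in $S_t$. By \eqref{eq:ents}, this equals $(\beta/2+O(A))(w-\xi)^2\ge0$.
\item The derivative of the second factor multiplies $\dot\gamma\phi_1-\psi_1\ge c(w_\gamma-\xi)^2-Cc_R$.
\item Since $\phi_1$ is uniformly concave, the interface term of $\cP_{\phi_1}$ is coercive.
\end{itemize}
Collecting the errors, we obtain
\begin{equation}\label{eq:lens}
\int_{\{L\ge2\sqrt s\}}(w_\gamma-\xi)^2dt+\iint\chi(j_1^2+j_2^2)\ls A\iint_{\mathcal D}d^2+s^{1-\alpha_0/2} .
\end{equation}

To absorb the first term on the right, take a time interval of length between $1$ and $2$, and let $D$ be the integral of $d^2$ over the corresponding part of $\mathcal D\cup\mathcal B$. During this interval, the boundary of the lens moves by $O(1+D)$. Apply Lemma~\ref{lem:hypo} with a time-independent $R$-cutoff supported where $\chi=1$ throughout the interval. The rest of the lens lies in $\mathcal B$ if $D\le R$. Otherwise it has area $O(D)$ and contributes $O(A^2D)$. Summing,
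\[
\iint_{\mathcal D}d^2\ls\iint\chi(j_1^2+j_2^2)+s^{1-\alpha_0/2} .
\]
So the first integral in \eqref{eq:lens} is $O(s^{1-\alpha_0/2})$, and the Cauchy--Schwarz inequality gives \eqref{eq:hump}.

\emph{Step 2: summation.} Let $\xi(s)$ be the level for which $\dot L$ has mean zero over backward times $[s,2s]$. It equals the mean of $w_\gamma$ there, up to $O(A^2)$. We have $\partial_\xi\dot L=-\beta+O(A)$.

If $\xi(2s)-\xi(s)$ exceeded a large multiple of $s^{-\alpha_0/4}$, then for the level halfway between them $L$ would first rise and then fall, in violation of \eqref{eq:hump}. Hence $\xi(s)\ge\xi(2s)-Cs^{-\alpha_0/4}$. Starting from $s_0=\rho_0A^{-1-\theta}$, these errors sum to $O(A^2)$ if $M_0$ is large.

Apply Lemma~\ref{lem:straight} with $\eta=A^{2\theta}$ at both ends. On backward times $[0,2s_0]$ it gives
\[
\av{u_1}_{\rho_0}\ge\xi(s_0)-w(\ub)-o(A).
\]
For the last dyadic $s$, which is comparable to $T$, it shows that $\xi(s)-w(\ub)$ is within $o(A)$ of an average of $u_1$ at resolution $A^{1+\theta}T$. That average is at least $-C\eps_0A-o(A)$ by hypothesis.
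\end{proof}

\subsection{An upper bound for their sum}
Let $V=w+z$. In gas dynamics, an upper bound on $V$ is a lower bound on the density, and it does not follow from invariant regions. The idea is that a shock inside the backward characteristic triangle of a point lowers $V$ at that point. At a maximum of $V$, this triangle must therefore be calm.

\begin{lemma}\label{lem:upper}
On $\Delta_A(P,AT)$ we have $\av{u_1+u_2}_{\rho_0}\le C\eps_0A+o(A)$.
\end{lemma}
\begin{proof}
\emph{Step 1: an extremal point.} Let $\tau(P')$ be the least $\tau$ with $P'\in\Delta_A(P,\tau)$. Call $(P',m,r)$ \emph{admissible} if $P'$ is $(m,r)$-calm around $u(P')$ and
\[
\tau(P')\le T/4,\qquad m\le1,\qquad m^{-M}\le r\le\min(m,A^2)^MT .
\]
For a large constant $B$, define
\[
\Psi(P',m,r)=V(u(P'))-V(\ub)-Bm+2B(r/T)^{1/M}-BA\tau(P')/T .
\]
It suffices to prove that $\sup\Psi\le C\eps_0A+o(A)$. Indeed, by Lemma~\ref{lem:quiet}(c), most points of an averaging interval are admissible with $m=A^{1+\theta_1}$ and $r=m^{-M}$.

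Let $(P_0,m,r)$ attain the supremum up to $1/T$, which is at most $m^2$. We may assume $\Psi>0$ there. Then $m\ls A$ and $\tau(P_0)\le T/8$.

If $(r/T)^{1/M}\ge A^2/2$, apply Lemma~\ref{lem:chain} between the resolutions $mr$ and $\rho$. It gives $V(u(P_0))-V(\ub)\le Cm+C\eps_0A+o(A)$, and we are done if $B\ge C$. So we assume $(r/T)^{1/M}<A^2/2$, and construct a better triple.

From now on the base state is $u(P_0)$, with Riemann invariants $(\xi,\zeta)$, and $s$ denotes time before $P_0$. We only use points within distance $Crm^{-M/4}$ of $P_0$. There $|u-u(P_0)|\le2A$, and the last term of $\Psi$ varies by at most $m^2$.

\emph{Step 2: an envelope.} Let $\gamma_1$ and $\gamma_2$ be characteristics of the two families from $P_0$, so that $\gamma_2$ lies to the left of $\gamma_1$. Fix $\omega=\theta_1/10$, and take $M$ large in terms of $\omega$ and $\alpha_0$. For $S>0$ put
\[
a_S(s)=m^{1-\omega}\max(1,s/S)^\omega .
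\]
Let $H(S)$ be the following statement: for all $s\le rm^{-M/4}$ and all amplitudes $a\ge a_S(s)$,
\begin{equation}\label{eq:H}
|u-u(P_0)|\le a\qquad\text{for }\gamma_2-a^{1+\omega}s\le x\le\gamma_1+a^{1+\omega}s .
\end{equation}
The bound \eqref{eq:H} is automatic if $a\ge2A$. It is also automatic if $s\le m^2r$, because $P_0$ is $(m,r)$-calm. Hence $H(m^{2+1/\omega}r)$ holds. We will show that $H(S)$ implies $H(2S)$ for $S\le rm^{-20}$.

Assume $H(S)$. Let $s\ge m^2r$, and let $a$ be an amplitude with $4a_S(s)\le a\le\max(CA,4m^{1-\omega})$. Put
\[
T_a=ca^\omega s,\qquad\rho_a=a^{1+3\theta/2}T_a .
\]
Call \emph{inner} the points, at backward times near $s$, which lie within $a^{1+\omega}s/4$ of $[\gamma_2,\gamma_1]$. By \eqref{eq:H} and \eqref{eq:cost}, inner points are $(a,CT_a)$-calm.

Since $s\ge m^{2-M}$, the bound \eqref{eq:cost} also shows that Lemma~\ref{lem:straight} applies, with amplitude $a$ and $\eta=a^{2\theta}$, on every window of duration $T_a$ of an inner characteristic. On such a window, $w_\gamma$ is within $Ca^{1+\theta}$ of a constant in mean square. Comparing overlapping windows, we find that this constant changes by $O(a^{1+\theta-\omega})$ while $s$ doubles.

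\emph{Step 3: lower bounds.} We claim that at inner points
\begin{equation}\label{eq:low}
\av w_{\rho_a}\ge\xi-C\Big(m+a^{1+\theta/4}+\frac{(x-\gamma_1)_+}{T_a}\Big),\qquad
\av z_{\rho_a}\ge\zeta-C\Big(m+a^{1+\theta/4}+\frac{(\gamma_2-x)_+}{T_a}\Big).
\end{equation}
By symmetry it suffices to treat $w$.

On $\gamma_1$ we have $w=\xi+O(m)$ up to backward time $m^2r$. Sum the changes over dyadic times $s'\le s$, using the amplitude $4a_S(s')$. There are $O(|\log m|)$ terms with $s'\le S$, and the others grow geometrically. So the window constant $p$ of $\gamma_1$ at time $s$ is $\xi+O(m+a^{1+\theta/2})$. By Lemma~\ref{lem:straight} and \eqref{eq:pot}, the bound \eqref{eq:low} follows to the right of $\gamma_1$, and within $Ca^{1+\theta/2}T_a$ of it.

For a point further left, let $\gamma'$ be a $1$-characteristic from the right endpoint of its averaging interval, and let $p'$ be its first window constant. Lemma~\ref{lem:straight} gives $\av w_{\rho_a}\ge p'-Ca^{1+\theta/2}$.

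Follow both curves back to time $s_1=sa^{-1-\theta/4}$, or until they meet. At time $s'$ use the amplitude $a(s'/s)^\omega\le a^{1-2\omega}$. Both window constants change by $O(a^{1+\theta/2})$ in total.

If the curves meet, they do so after a time at least $a^{\theta/2}T_a$. Lemma~\ref{lem:straight} then evaluates the same average of $w$ at the meeting point in two ways, and gives $p-p'=O(a^{1+\theta/2})$.

If they do not meet, let $Y$ be the potential of the conserved density $1+\beta'u_2/(\lb_2-\lb_1)$, in physical units. By Lemma~\ref{lem:flux}, along either curve
\[
\frac{dY}{dt}=\beta(w_\gamma-\xi)+O(a^{2-4\omega}+c_4).
\]
The difference $Y_{\gamma_1}-Y_{\gamma'}$ is $O(s)$ at time $s$, and is still positive at time $s_1$. Hence
\[
p-p'\ls s/s_1+a^{1+\theta/2}\ls a^{1+\theta/4} .
\]
This proves \eqref{eq:low}.

\emph{Step 4: an upper bound.} Put $m'=\max(a^{1+\theta_1},m^{1-\omega/2})$. By Lemma~\ref{lem:quiet}(c), outside a fraction $a^{\theta_1}$ of an inner averaging interval, the triple $(P',m',m'^{-M})$ is admissible. Here we used $m'^{-M}\le m^{M\omega/2}r$ and $a^5\rho_a\ge m^9r$. Maximality gives $V(u(P'))\le\xi+\zeta+4Bm'$ at these points. Therefore
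\begin{equation}\label{eq:up}
\av V_{\rho_a}\le\xi+\zeta+CBm' .
\end{equation}

\emph{Step 5: improving the envelope.} Let $a_{2S}(s)\le a'<2A$, and take $a=\Lambda a'$ with a large constant $\Lambda$. Within $2a'^{1+\omega}s$ of $[\gamma_2,\gamma_1]$, the distance terms in \eqref{eq:low} are $O(\Lambda^{-\omega}a')$. All other errors in \eqref{eq:low} and \eqref{eq:up} are $o(a')$, since $a'\ge m^{1-\omega}$. Thus
\[
|\av u_{\rho_a}-u(P_0)|\ls\Lambda^{-\omega}a'
\]
on this set. Apply Lemma~\ref{lem:sup} with amplitude $a$ and height $\Lambda^{-2}T_a$. It gives $|u-u(P_0)|\le C\Lambda^{-\omega}a'$ within $a'^{1+\omega}s$ of $[\gamma_2,\gamma_1]$. For large $\Lambda$ this is $H(2S)$.

\emph{Step 6: the contradiction.} We have obtained $H(S)$ for some $S\approx rm^{-20}$. Use \eqref{eq:low} at $s=S$ with $a=4m^{1-\omega}$, midway between the two curves. It gives $\av V_{\rho_a}\ge\xi+\zeta-Cm$.

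By Lemma~\ref{lem:quiet}(c), some point $P'$ has $V(u(P'))\ge\xi+\zeta-Cm$, with $C$ independent of $B$, and satisfies $|u-u(P')|\le m/2$ on a box of side $r/m$. Set
\[
r''=2^Mr,\qquad m''=\max\big(m/2,(r''/T)^{1/M}\big).
\]
The triple $(P',m'',r'')$ is admissible. In either case of the maximum, it increases $\Psi$ by at least $Bm/2-Cm$. For large $B$ this contradicts the choice of $P_0$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:halve}]
Lemmas~\ref{lem:lower} and \ref{lem:upper} give $|\av u_{\rho_0}-\ub|\le C\eps_0A+o(A)$ on $\Delta_A(P,AT)$. Since $\rho_0$ is a fixed power of $A$, Lemma~\ref{lem:chain} yields
\[
|\av u_{L\ell}-\ub|\le(C\eps_0+o(1)+C_1L^{-\theta})A
\]
on the triangle required by Lemma~\ref{lem:layer}. The constants $C$ and $C_1$ do not depend on $\eps_0$. Choose $\eps_0$ with $C\eps_0<1/(2n)$, and then $A_0$ small. Lemma~\ref{lem:layer} completes the induction.
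\end{proof}

\section{Global boundedness and convergence}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
The scheme is a locally Lipschitz ordinary differential equation in the space of bounded piecewise polynomials. Let $A=C_*\delta\le A_0$ and $\ub=u_*$. Suppose that $t_*$ is the first time at which $\|u-u_*\|_\infty=A$.

Let $\Lambda$ be a large constant. For $t\le\min(t_*,\Lambda\ell/A)$, equations \eqref{eq:duh} and \eqref{eq:kernel} give
\[
\|u(t)-u_*\|_\infty\ls\delta+A\int_0^t(t-t')^{-1/2k}\|u(t')-u_*\|_\infty\,dt' .
\]
Since $A(\ell/A)^{1-1/2k}=1$, the singular Gronwall inequality bounds the left side by $C(\Lambda)\delta$. Thus $t_*\ge\Lambda\ell/A$ if $C_*\ge2C(\Lambda)$.

Let $t_1=t_*/K$ with $K$ large, and take $\Lambda\gg K$. Test the conservation law for $u_i$ with a cutoff which moves with speed $\lb_i$ and has transitions of width $At_1$. By Lemma~\ref{lem:bal} and \eqref{eq:D}, every interval $I$ satisfies
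\[
\Big|\int_Iu_i(t_1)\Big|\ls\delta|I|+A^2t_1 .
\]
Apply Proposition~\ref{prop:HL} to tubes from $t_1$ to any $t\in[t_*/2,t_*]$, and put $\eps=(A+\ell/(At_*))^\theta$. The Hopf--Lax data are within $C/K+C(K)\eps^2$ of a function with Lipschitz constant $C\delta/A$. Comparing a minimizing line with the vertical line gives
\[
|v(1,\cdot)|\ls\delta/A+K^{-1/2}+C(K)\eps .
\]
Hence, with $\rho_1=\eps^{3/2}At_*$,
\[
|\av u_{\rho_1}-u_*|\le C\big(1/C_*+K^{-1/2}+C(K)\eps^{1/2}\big)A\qquad\text{for }t_*/2\le t\le t_* .
\]
The factor multiplying $A$ can be made as small as we wish by choosing $K$, $\Lambda$, $A_0$ and $C_*$ in that order.

If $t_*\ge A^{-4}$, use Lemma~\ref{lem:chain} to reach resolution $A^2t_*/4$, and apply Proposition~\ref{prop:halve} with $T=t_*/4$. If $t_*<A^{-4}$, use Lemma~\ref{lem:chain} to reach the resolutions $L\ell$, and apply Lemma~\ref{lem:layer}. In both cases the logarithm is $O(|\log A|)$, and we obtain $\|u(t_*)-u_*\|_\infty\le A/2$. This is a contradiction, so the bound holds for all time and the solution is global.
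\end{proof}

We use the following theorem of DiPerna \cite{DiP}. Consider a strictly hyperbolic, genuinely nonlinear system of two equations with a convex entropy, and a sequence $u_h$ with values in a small ball of the state space. If $\phi(u_h)_t+\psi(u_h)_x$ is relatively compact in $H^{-1}_{\rm loc}$ for every smooth entropy pair, then a subsequence converges almost everywhere.

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The projection is bounded on $L^\infty$, so Theorem~\ref{thm:bound} applies. Fix $A=A_0$ and return to the original variables. By \eqref{eq:D}, $\iint d^2\ls h$ on bounded sets. In particular $E\to0$ and $s\to0$ in $L^2_{\rm loc}$.

Mollify $\phi(u_h)$ and $\psi(u_h)$ in $x$ at scale $h$. This changes them by terms tending to zero in $L^2_{\rm loc}$. By Lemma~\ref{lem:bal}, the mollified production, tested with $\chi$ of fixed compact support, is
\[
O\big(\|\chi\|_\infty+h^{1/2}\|\chi_x\|_{L^2}\big).
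\]
The production is therefore a bounded sequence of measures plus a sequence tending to zero in $H^{-1}_{\rm loc}$. It is also bounded in $W^{-1,\infty}$. Murat's lemma \cite{Mur} and DiPerna's theorem give an almost everywhere convergent subsequence.

Since $E\to0$, the limit is a weak solution with data $u_0$. For $\phi=U$ and $\chi=\vartheta^{2k}$ with $\vartheta$ smooth, Lemma~\ref{lem:hypo} absorbs the term $A\iint\chi d^2$ of Lemma~\ref{lem:bal} into the interface term. The other errors tend to zero. Such $\chi$ approximate all nonnegative test functions in $C^1$, which proves the entropy inequality.
\end{proof}

\section{Conclusions}

For one-dimensional isentropic gas dynamics and related systems, interface dissipation alone keeps an entropy stable DG method of any degree bounded and makes it converge through shocks, provided that the data have small oscillation. The convergence is along subsequences, as in the compensated compactness theory for first order schemes \cite{DiP,DCL}. The whole family converges whenever the entropy solution is unique, for example while it is Lipschitz. We do not prove uniqueness of the limit. See \cite{CKV,Tal} for the present state of that question.

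The analysis is semi-discrete and uses a uniform mesh. It excludes sonic states, collocated Gauss--Lobatto quadrature, large data, and the non-isentropic Euler equations used in the experiments of \cite{Chan}. The last case requires new ideas, since our proof uses Riemann invariants and genuine nonlinearity of every family.

\appendix
\section{A Liouville theorem for the hyperviscous Burgers equation}

\begin{lemma}\label{lem:liou}
Let $k\ge2$ and $\mu>0$. Let $v$ be a bounded mild solution of $v_t+vv_y+\mu(-\partial_y^2)^kv=0$ on $(-\infty,0]\times\mathbb R$, whose means over intervals of length $L\ge1$ are $O(L^{-\theta})$. Then $v(0,\cdot)=0$.
\end{lemma}
\begin{proof}
By parabolic regularity, all derivatives of $v$ are bounded. Let $\Phi_y=v$ and $\Phi_t+v^2/2+\mu(-\partial_y^2)^k\Phi=0$.

\emph{Step 1.} Let $T$ be large and $\sigma=\log^2T$. We show that, on $[-T,0]$, $\Phi$ is within $C\sigma$ of the Hopf--Lax solution with the same values at time $-T$. Take
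\[
\Psi=\frac{(y-y_0)^2}{2\tau},\quad\tau=t+T+\sigma,\qquad\text{or}\qquad\Psi=-\frac{(y-y_0)^2}{2\tau},\quad\tau=t_0+\sigma-t,\ \ t\le t_0 .
\]
In both cases $G=\Phi-\Psi$ and $p=G_y$ satisfy
\[
G_t+\Psi_yp+p^2/2+\mu(-\partial_y^2)^kG=0 .
\]
We use the weight $W=e^{G/\kappa}$ in the first case and $W=e^{-G/\kappa}$ in the second, where $\kappa$ is a large constant.

On $|y-y_0|\ge C\tau$ the weight has a Gaussian tail, and all terms below contribute at most $T^{-10}\int W$. Elsewhere $p$ and its derivatives are bounded, and $W$ changes by a bounded factor on unit intervals. Interpolation inequalities on unit intervals can therefore be summed with weight $W$.

In the first case, $k$ integrations by parts give
\[
\frac d{dt}\int W\le\Big(\frac1\tau+T^{-9}\Big)\int W-\frac1{2\kappa}\int p^2W-\frac\mu{\kappa^2}\int|\partial^{k-1}p|^2W+\frac C{\kappa^3}\sum_{m<k}\int|\partial^mp|^2W .
\]
The last term is absorbed for large $\kappa$. Thus $\sup G$ increases by at most $C\log T$, which gives the upper bound.

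In the second case, let $I=\int(p^2/2+1/T)W$ and $D=\int|\partial^kp|^2W$. A direct computation gives
\[
I'\le\Big(\frac1\tau+T^{-9}\Big)I+\frac1\kappa\int\Big(\frac{p^2}{2T}-\frac{p^4}{12}\Big)W-\mu D+\frac C\kappa\int|\partial^kp|\Big(T^{-2}+\sum_{m<k}|\partial^mp|^2\Big)W .
\]
By interpolation, $\int|\partial^mp|^4W\ls\int p^4W+D$ for $m<k$, up to the tail. For large $\kappa$ the last term is absorbed, and $I'\le(1/\tau+C/T)I$. Thus $\inf G$ decreases by at most $C\log T$, which gives the lower bound.

\emph{Step 2.} The increments of $\Phi(-T,\cdot)$ over length $L$ are $O(1+L^{1-\theta})$. Hence the Hopf--Lax solution has slope $O(T^{-c})$ for $t\ge-T/2$. Choosing $T$ to be a large power of $2+|t|+|y|$ gives
\[
|\Phi(t,y)-\Phi(0,0)|\ls\log^2(2+|t|+|y|).
\]

\emph{Step 3.} Let $\chi={\rm sech}(y/L)$, $I=\int\chi v^2$ and $D=\int\chi|\partial^kv|^2$. Integrating the equation for $\Phi$ against $\chi$ gives
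\[
\int_{-L^3}^0I\,dt\ls L\log^2L .
\]
In particular, $I\le1/L$ at some time in $[-L^3,0]$. The energy identity and interpolation give
\[
I'\le-\mu D+\frac CL\int\chi|v|^3+\frac C{L^2}I .
\]
Mollify $v$ at scale $l=L^{1/4k}$, with a kernel whose moments of orders $1,\dots,k$ vanish. The mollified function is $O(l^{-\theta})$, so
\[
\int\chi|v|^3\ls l^{-\theta}I+l^k(DI)^{1/2} .
\]
Hence $I'\ls L^{-1-\theta/4k}I$, and $I(0)\ls1/L+L^{-\theta/4k}\log^2L$. Letting $L\to\infty$ proves the lemma.
\end{proof}

\end{document}
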